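\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryst}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Obs}{Obs}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PR}{\mathbf{P}}

\title{Amenability at infinity of groups acting on Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

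\begin{document}
\maketitle

\begin{abstract}
We show that a group of isometries of a Hadamard manifold with finite critical exponent acts amenably on some compact space. The curvature need not be bounded below, and the dimension may be infinite. Orbit growth up to $\exp(R^2/\log^{1+\eps}R)$ is allowed. This follows from a general fact: every bounded geometry space without property (A) carries measures of arbitrarily large entropy $H$ which satisfy a Poincar\'e inequality with constant $H\log^{1+\eps}H$. This constant is optimal up to the logarithm.
\end{abstract}

\section*{Introduction}

A countable group is \emph{amenable at infinity}, or \emph{exact}, if it has a topologically amenable action on a compact space. This is equivalent to Yu's property (A) \cite{HR,BO}. It implies that the group embeds coarsely in a Hilbert space \cite{Yu}, and that its Baum--Connes assembly map with arbitrary coefficients is split injective \cite{Hig}.

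Many examples come from non-positive curvature. For a symmetric space of non-compact type, one uses the action on the flag manifold. For a locally finite building of any type, L\'ecureux \cite{Le} used the combinatorial compactification. His measures live on sectors, which have polynomial growth, and which meet whenever they point in the same direction. On a general Hadamard manifold no such structure is available, and the action on the visual boundary need not be amenable.

Yet the Novikov conjecture is known in this generality. It was proved by Kasparov \cite{Kas} for groups acting properly on Hadamard manifolds. Gong, Wu and Yu \cite{GWY} extended it to a large class of \emph{Hilbert--Hadamard spaces}, that is, of complete CAT(0) spaces whose tangent cones embed isometrically in Hilbert spaces. Their motivating example is the space of $L^2$-Riemannian metrics on a closed manifold. One may ask when these results are accompanied by an amenable action. We show that a bound on the growth of one orbit is enough.

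\begin{theoremA}
Let $Y$ be a Hadamard manifold, of finite or infinite dimension, or more generally a Hilbert--Hadamard space. Let $\Gamma$ be a group acting on $Y$ by isometries. Assume that, for some $o\in Y$ and some $a>1$,
$$\log\big|\{\gamma\in\Gamma \mid d(o,\gamma o)\leqslant R\}\big|=O\left(\frac{R^2}{(\log R)^a}\right).$$
Then $\Gamma$ is amenable at infinity.
\end{theoremA}

The assumption holds as soon as the critical exponent of $\Gamma$ is finite. It also holds if $\Gamma$ is finitely generated and has an undistorted orbit. For diffeomorphism groups, we obtain the following.

\begin{corollaryst}
Let $\Gamma$ be a group of volume preserving diffeomorphisms of a closed Riemannian manifold $M$. Assume that, for some $\beta<2$ and all large $R$, at most $\exp(R^\beta)$ elements $\gamma\in\Gamma$ satisfy $\int_M(\log\Vert D\gamma\Vert)^2\,d\vol\leqslant R^2$. Then $\Gamma$ is amenable at infinity.
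\end{corollaryst}

If these sets are only assumed to be finite, \cite{GWY} gives the rational injectivity of the assembly map. Under our growth assumption, injectivity holds integrally and with all coefficients.

The group action plays no role in the proof, so there is also a non-equivariant statement. When $Y$ is a Hilbert space, it is the theorem of Guentner and Kaminker \cite{GK}.

\begin{corollaryst}
A connected graph of bounded degree which admits a map of compression exponent larger than $1/2$ to a Hilbert--Hadamard space $Y$ has property (A).
\end{corollaryst}

Theorem A is deduced from a result which involves no curvature. Expanders do not have property (A), but they are not the only obstruction \cite{AGS}. We show that a substitute for them is always present. Write $H(\mu)$ for the Shannon entropy of a measure $\mu$.

\begin{theoremB}
Let $X$ be a metric space of bounded geometry without property (A). There exists $r>0$ for which the following holds. Let $\psi:[0,\infty)\to(0,\infty)$ be continuous and non-decreasing, with $\int_0^\infty du/\psi(u)<\infty$. Then there are finitely supported probability measures $\mu$ on $X$, of arbitrarily large entropy, such that every map $f$ from $\Supp\mu$ to a Hilbert space satisfies
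$$\Var_\mu(f)\leqslant \psi\big(H(\mu)\big)\sum_{x\in\Supp\mu}\mu(x)\max_{\substack{y\in\Supp\mu\\ d(x,y)\leqslant r}}\Vert f(x)-f(y)\Vert^2 .$$
\end{theoremB}

On a support of $n$ points, this is a spectral gap of at least $(\log n)^{-1-\eps}$. The exponent is what matters. The usual method of repeated bisection, followed by Cheeger's inequality, gives $(\log n)^{-2-\eps}$. Distances in a bounded degree graph on $n$ vertices may all be $O(\log n)$, and the weaker bound then says nothing about Lipschitz maps.

Theorem B implies that a space with the growth allowed in Theorem A has property (A) whenever it embeds in Hilbert space with finite \emph{average} distortion (Theorem \ref{average}). Here the embedding may change with the measure used to compute the average. This freedom is what allows us to treat curved spaces.

\medskip
Here is how these results compare with earlier ones. The argument of \cite{GK} rests on a Gaussian kernel of positive type, hence on a single embedding of the whole space. Tessera \cite{Te} related quantitative forms of property (A) to compression and to Poincar\'e inequalities. Roe and Willett \cite{RW} used Sako's theorem \cite{Sa} to extract weak expanders from spaces without property (A), and we start from the same theorem. Very recently, it was proved in \cite{LI} that nets in proper cocompact CAT(0) spaces have property (A), by an argument which also involves $\ell^2$ partitions of unity on finite sets. The case of Theorem A where $Y$ is a cocompact finite-dimensional manifold is therefore due to \cite{LI}. That paper allows arbitrary tangent cones, whereas we need neither local compactness nor cocompactness.

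Our results fall short of a complete picture in two ways. Unlike \cite{Le}, we obtain no geometric description of the compact space. Moreover, we do not reach growth $\exp(CR^2)$, where the metric statement is false (Example \ref{sharp}). Thompson's group $F$ has Hilbert compression exactly $1/2$ \cite{AGuS}, and we do not decide whether it is exact.

\medskip
The idea of the proof is as follows. If property (A) fails, there are operators $T$ of bounded propagation whose norm can only be approached by vectors of large entropy. We maximise $\langle T\xi,\xi\rangle$ minus a small concave function of the entropy of $|\xi|^2$. Splitting a maximiser along a function $g$ costs the Dirichlet energy of $g$, and lowers the entropy by an amount proportional to its variance. Maximality then gives Theorem B. Slowly varying penalties of this kind appear in the construction of sublinear expanders by Koml\'os and Szemer\'edi \cite{KS}, and extremals of entropy functionals in the work of Rothaus \cite{Ro}. The splitting is one step of a localization scheme in the sense of Eldan \cite{El}, and its cost is computed as in the IMS localization formula \cite{Si}. To pass to Hadamard spaces we linearise at a barycentre, as in \cite{Gr,IN}.

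\medskip
{\bf Structure of the paper.} Section \ref{hadamard} is about Hadamard spaces and average distortion. Section \ref{entropy} compares the entropy of a measure with its spread. Section \ref{amenability} collects what we need on amenability. Theorem B is proved in Section \ref{metric}, and Theorem A and its corollaries in Section \ref{final}.

\section{Hadamard spaces}\label{hadamard}

The material in this section is known. We refer to \cite{BH} for CAT(0) spaces and to \cite{Na} for average distortion.

\subsection{Average distortion}

Let $Y$ be a metric space. We denote by $\PR(Y)$ the set of \emph{finitely supported} probability measures on $Y$. For $\mu\in\PR(Y)$ and a map $f$ from $\Supp\mu$ to a real Hilbert space, we set
$$\Var_\mu(f)=\int\Big\Vert f-\int f\,d\mu\Big\Vert^2d\mu=\int\Vert f\Vert^2d\mu-\Big\Vert\int f\,d\mu\Big\Vert^2 .$$

\begin{definition}
The \emph{spread} of $\mu$ is $s(\mu)=\iint d(x,y)^2\,d\mu(x)\,d\mu(y)$. Its \emph{observable variance} $\Obs(\mu)$ is the supremum of $\Var_\mu(f)$ over all $1$-Lipschitz maps $f$ from $\Supp\mu$ to Hilbert spaces.

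We say that $Y$ has \emph{finite average distortion} if there is $c>0$ such that $\Obs(\mu)\geqslant c\,s(\mu)$ for every $\mu\in\PR(Y)$.
\end{definition}

This property passes to subsets.

\subsection{Linearisation at a barycentre}

Let $Y$ be a complete CAT(0) space and let $b\in Y$. The tangent cone $T_bY$ is the Euclidean cone over the space of directions at $b$. The map $\log_b:Y\to T_bY$ sends $x$ to the point at distance $d(b,x)$ from the apex, in the direction of $[b,x]$. It satisfies
\begin{equation}\label{cosine}
d(\log_bx,\log_by)^2=d(b,x)^2+d(b,y)^2-2\,d(b,x)\,d(b,y)\cos\angle_b(x,y).
\end{equation}
Angles are bounded above by comparison angles, so $\log_b$ is $1$-Lipschitz.

\begin{definition}[\cite{GWY}]
A \emph{Hilbert--Hadamard space} is a complete CAT(0) space each of whose tangent cones embeds isometrically in a Hilbert space.
\end{definition}

\begin{example}
A complete, simply connected manifold of non-positive sectional curvature, modelled on a Hilbert space of finite or infinite dimension, is a Hilbert--Hadamard space.
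\end{example}

\begin{example}\label{metrics}
Let $M$ be a closed Riemannian manifold of dimension $n$. The inner products on a tangent space which induce the given volume form a copy of the symmetric space $\mathrm{SL}_n(\R)/\mathrm{SO}(n)$. The square integrable sections of this bundle form a Hilbert--Hadamard space for the $L^2$-distance. Volume preserving diffeomorphisms act on it by isometries \cite{GWY}.
\end{example}

\begin{lemma}\label{barycentre}
If $Y$ is a Hilbert--Hadamard space, then $\Obs(\mu)\geqslant s(\mu)/4$ for every $\mu\in\PR(Y)$.
\end{lemma}

\begin{proof}
The function $z\mapsto\int d(z,x)^2d\mu(x)$ is continuous and strongly convex, so it attains its minimum at a point $b$, the barycentre of $\mu$. Let $f$ be the composition of $\log_b$ with an isometric embedding of $T_bY$ in a Hilbert space which sends the apex to $0$. Then $f$ is $1$-Lipschitz and $\Vert f(x)\Vert=d(b,x)$. By (\ref{cosine}), for $x,y\neq b$,
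$$\langle f(x),f(y)\rangle=d(b,x)\,d(b,y)\cos\angle_b(x,y).$$

Let $y\neq b$, and let $\sigma:[0,1]\to Y$ be the geodesic from $b$ to $y$. By the first variation formula \cite[II.3.6]{BH}, the right derivative of $d(\sigma(t),x)^2$ at $t=0$ is $-2\langle f(x),f(y)\rangle$. This is also true for $x=b$. Since $b$ is a minimum, we get $\langle\int f\,d\mu,f(y)\rangle\leqslant0$ for all $y\in Y$. Integrating in $y$ gives $\int f\,d\mu=0$. Hence $\Var_\mu(f)=\int d(b,x)^2d\mu(x)$. This is at least $s(\mu)/4$, because $d(x,y)^2\leqslant2d(b,x)^2+2d(b,y)^2$.
\end{proof}

\begin{example}\label{IN}
Let $Y$ be any complete CAT(0) space, and let $\mu\in\PR(Y)$ be a non-Dirac measure with barycentre $b$. Consider the infimum of $\Vert\int f\,d\mu\Vert^2/\int\Vert f\Vert^2d\mu$ over all $1$-Lipschitz maps $f$ from $\Supp\mu$ to a Hilbert space such that $\Vert f(x)\Vert=d(b,x)$. Its supremum over $\mu$ is the invariant $\delta(Y)$ of Izeki and Nayatani \cite{IN}. By definition, $\Obs(\mu)\geqslant(1-\delta(Y))\,s(\mu)/4$. So $Y$ has finite average distortion whenever $\delta(Y)<1$.
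\end{example}

\section{Entropy and growth}\label{entropy}

For a metric space $X$, let $V(R)$ be the supremum of the cardinalities of closed balls of radius $R$.

\begin{definition}
The space $X$ has \emph{bounded geometry} if $V(R)$ is finite for every $R$. It has \emph{subgaussian growth} if moreover $\log V(R)=O(R^2/(\log R)^a)$ for some $a>1$.
\end{definition}

The entropy of $\mu\in\PR(X)$ is $H(\mu)=-\sum_x\mu(x)\log\mu(x)$, with $0\log0=0$. We use Gibbs' inequality: if $q$ is a positive function with $\sum_xq(x)\leqslant1$, then $H(\mu)\leqslant\int\log(1/q)\,d\mu$.

\begin{lemma}\label{growth}
Assume that $\log V(R)=O(R^2/(\log R)^a)$, with $a\geqslant0$. There is $c>0$ such that every $\mu\in\PR(X)$ of large enough entropy satisfies
$$s(\mu)\geqslant c\,H(\mu)\big(\log H(\mu)\big)^a .$$
\end{lemma}

\begin{proof}
Write $s=s(\mu)$ and $H=H(\mu)$. By averaging, there is $o\in\Supp\mu$ with $\int d(o,x)^2d\mu(x)\leqslant s$. Put $n(x)=\lceil d(o,x)\rceil$ and
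$$q(x)=\frac1{2\,(n(x)+1)^2\,V(n(x))}.$$
At most $V(n)$ points satisfy $n(x)=n$, so $\sum_xq(x)\leqslant\pi^2/12<1$.

The function $u\mapsto u/(\log u)^a$ is increasing and concave for $u\geqslant u_0=e^{a+1}$. Define
$$w(u)=C\,\frac{u+u_0}{(\log(u+u_0))^a}\qquad(u\geqslant0).$$
By the growth assumption, we may choose $C$, depending only on $X$ and $a$, such that $\log(1/q(x))\leqslant w(d(o,x)^2)$ for all $x$. The inequalities of Gibbs and Jensen give $H\leqslant w(s)$.

In particular, if $H$ is large then $s\geqslant u_0$ and $\log s\geqslant\frac12\log H$. In that case
$$H\leqslant\frac{2Cs}{(\log s)^a}\leqslant\frac{2^{a+1}Cs}{(\log H)^a}.\qedhere$$
\end{proof}

\section{Amenability}\label{amenability}

We refer to \cite[Chapters 4 and 5]{BO} for the following notions.

\begin{definition}
An action of a countable group $\Gamma$ on a compact space $K$ is \emph{topologically amenable} if there are continuous maps $m_n$ from $K$ to the set of probability measures on $\Gamma$ such that $\sup_{z\in K}\Vert m_n(\gamma z)-\gamma m_n(z)\Vert_1$ tends to $0$ for each $\gamma\in\Gamma$.
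\end{definition}

\begin{definition}
A metric space $X$ of bounded geometry has \emph{property (A)} if, for all $r,\eps>0$, there are $S>0$ and measures $m_x\in\PR(B(x,S))$, for $x\in X$, such that $\Vert m_x-m_y\Vert_1\leqslant\eps$ whenever $d(x,y)\leqslant r$.
\end{definition}

Property (A) is invariant under coarse equivalence. A countable group is amenable at infinity if and only if it has property (A) for a proper left-invariant metric \cite{HR,BO}.

We will not construct the measures $m_x$ directly, but use a dual characterisation. A bounded operator $T$ on $\ell^2(X)$, with matrix $(T_{xy})$, has \emph{propagation at most $r$} if $T_{xy}=0$ whenever $d(x,y)>r$.

\begin{theorem}[Sako \cite{Sa}]\label{sako}
A metric space $X$ of bounded geometry has property (A) if and only if the following holds. For all $r>0$ and $0<c<1$, there is $S>0$ such that, for every operator $U$ on $\ell^2(X)$ of norm $1$ and propagation at most $r$, some unit vector $\zeta$ satisfies $\diam(\Supp\zeta)\leqslant S$ and $\Vert U\zeta\Vert\geqslant c$.
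\end{theorem}

A finitely supported unit vector $\xi\in\ell^2(X)$ defines a measure $|\xi|^2\in\PR(X)$. The next proposition replaces the diameter by the entropy of this measure.

\begin{proposition}\label{witness}
Let $X$ be a metric space of bounded geometry without property (A). There are $r>0$ and $\eps>0$ with the following property. For every $h>0$, there is a positive operator $T$ on $\ell^2(X)$, of norm $1$ and propagation at most $r$, such that
$$\langle T\xi,\xi\rangle\leqslant1-2\eps$$
for every finitely supported unit vector $\xi$ with $H(|\xi|^2)\leqslant h$.
\end{proposition}

\begin{proof}
Let $(r_0,c)$ be a pair for which the condition of Theorem \ref{sako} fails. Put $r=2r_0$, and define $\eps$ by $c^2=1-4\eps$. Given $h$, let $L=e^{h/\eps^2}$. There is an operator $U$ of norm $1$ and propagation at most $r_0$ such that $\Vert U\zeta\Vert\leqslant c\Vert\zeta\Vert$ whenever $\diam(\Supp\zeta)\leqslant rL$. We take $T=U^*U$.

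Let $\xi$ be as in the statement, let $\mu=|\xi|^2$, and let $A=\{x\mid\mu(x)\geqslant1/L\}$. Then $|A|\leqslant L$. Outside $A$ we have $-\log\mu(x)\geqslant h/\eps^2$, so $\mu(X\setminus A)\leqslant\eps^2$. Thus the restriction $\xi'$ of $\xi$ to $A$ satisfies $\Vert\xi-\xi'\Vert\leqslant\eps$.

Join two points of $A$ when their distance is at most $r$. Let $\zeta_1,\dots,\zeta_k$ be the restrictions of $\xi$ to the connected components of this graph. Each component has diameter at most $rL$, and $\langle T\zeta_i,\zeta_j\rangle=0$ for $i\neq j$. Therefore
$$\langle T\xi',\xi'\rangle=\sum_i\Vert U\zeta_i\Vert^2\leqslant c^2=1-4\eps .$$
As $\Vert T\Vert=1$, we conclude that $\langle T\xi,\xi\rangle\leqslant\langle T\xi',\xi'\rangle+2\eps\leqslant1-2\eps$.
\end{proof}

\section{Amenability for metric spaces}\label{metric}

In this section we prove Theorem B, and deduce a criterion for property (A). The main step takes place on a finite set.

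\subsection{Maximisers of a penalised quadratic form}

\begin{lemma}\label{variation}
Let $F$ be a finite set, $T$ a self-adjoint operator on $\ell^2(F)$, and $h\geqslant0$. Let $\Phi:[0,\infty)\to\R$ be a function which is concave and differentiable on $(h,\infty)$. Assume that $\xi$ maximises
$$J(\xi)=\langle T\xi,\xi\rangle-\Phi\big(H(|\xi|^2)\big)$$
on the unit sphere of $\ell^2(F)$, and that $\mu=|\xi|^2$ satisfies $H(\mu)>h$. Then every map $f$ from $\Supp\mu$ to a Hilbert space satisfies
$$4\,\Phi'\big(H(\mu)\big)\Var_\mu(f)\leqslant\mathcal E(f),$$
where
$$\mathcal E(f)=\sum_{x,y\in\Supp\mu}|T_{xy}|\,|\xi(x)|\,|\xi(y)|\,\Vert f(x)-f(y)\Vert^2 .$$
\end{lemma}

\begin{proof}
The values of $f$ span a finite-dimensional space, and both sides are additive over its orthonormal coordinates. So it is enough to treat a real function $g$. Subtracting a constant, we may assume that $\int g\,d\mu=0$. For small $t>0$, we define two vectors with the same support as $\xi$ by
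$$\xi_\pm=\sqrt{1\pm tg}\;\xi .$$
They are unit vectors, because $g$ has mean zero. Let $\mu_\pm=|\xi_\pm|^2=(1\pm tg)\mu$. In what follows, $\xi$ and $g$ are fixed and $t$ tends to $0$.

\medskip
{\bf The quadratic form.} For $u,v=O(t)$, we have
$$\tfrac12\Big(\sqrt{(1+u)(1+v)}+\sqrt{(1-u)(1-v)}\Big)=1-\tfrac18(u-v)^2+O(t^4).$$
We apply this to $u=tg(x)$ and $v=tg(y)$, multiply by $T_{xy}\xi(y)\overline{\xi(x)}$, and sum over $x$ and $y$. This gives
\begin{equation}\label{form}
\tfrac12\big(\langle T\xi_+,\xi_+\rangle+\langle T\xi_-,\xi_-\rangle\big)\geqslant\langle T\xi,\xi\rangle-\frac{t^2}8\,\mathcal E(g)+O(t^4).
\end{equation}

\medskip
{\bf The entropy.} We have
$$H(\mu_\pm)=-\int(1\pm tg)\log\mu\;d\mu-\int(1\pm tg)\log(1\pm tg)\,d\mu .$$
Since $(1+u)\log(1+u)+(1-u)\log(1-u)=u^2+O(u^4)$, it follows that
$$\tfrac12\big(H(\mu_+)+H(\mu_-)\big)=H(\mu)-\frac{t^2}2\Var_\mu(g)+O(t^4).$$
For small $t$, both $H(\mu_+)$ and $H(\mu_-)$ lie in $(h,\infty)$, where $\Phi$ is concave. Hence
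\begin{equation}\label{penalty}
\begin{split}
\tfrac12\big(\Phi(H(\mu_+))+\Phi(H(\mu_-))\big)&\leqslant\Phi\Big(\tfrac12\big(H(\mu_+)+H(\mu_-)\big)\Big)\\
&=\Phi(H(\mu))-\frac{t^2}2\,\Phi'(H(\mu))\Var_\mu(g)+o(t^2).
\end{split}
\end{equation}

\medskip
{\bf Conclusion.} By maximality of $\xi$, together with (\ref{form}) and (\ref{penalty}),
$$0\geqslant\tfrac12\big(J(\xi_+)+J(\xi_-)\big)-J(\xi)\geqslant\frac{t^2}8\Big(4\,\Phi'(H(\mu))\Var_\mu(g)-\mathcal E(g)\Big)+o(t^2).$$
It remains to divide by $t^2$ and let $t$ tend to $0$.
\end{proof}

\subsection{Poincar\'e inequalities}

\begin{proof}[Proof of Theorem B]
Let $r$ and $\eps$ be given by Proposition \ref{witness}, and let $N=V(r)$. These numbers do not depend on $\psi$. Take any $h>0$ large enough that
$$N\int_h^\infty\frac{du}{\psi(u)}\leqslant\eps .$$
We will find a suitable measure of entropy larger than $h$.

Define $\Phi(v)=0$ for $v\leqslant h$, and $\Phi(v)=N\int_h^vdu/\psi(u)$ for $v\geqslant h$. This function is continuous and takes its values in $[0,\eps]$. On $(h,\infty)$ its derivative is $N/\psi$, which is non-increasing, so $\Phi$ is concave there.

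Let $T$ be the operator associated with $h$ by Proposition \ref{witness}. It is positive of norm $1$, so some unit vector $\xi_0$ with finite support $F$ satisfies $\langle T\xi_0,\xi_0\rangle>1-\eps$. The functional $J$ of Lemma \ref{variation}, built from the compression of $T$ to $\ell^2(F)$, is continuous on the unit sphere. Let $\xi$ be a maximiser, and let $\mu=|\xi|^2$. Then
$$\langle T\xi,\xi\rangle\geqslant J(\xi)\geqslant J(\xi_0)>1-2\eps .$$
By the choice of $T$, this forces $H(\mu)>h$. So Lemma \ref{variation} applies, and gives
$$\Var_\mu(f)\leqslant\frac{\psi(H(\mu))}{4N}\,\mathcal E(f).$$

It remains to bound $\mathcal E(f)$. We have $|T_{xy}|=|T_{yx}|\leqslant1$. For a given $x$, this coefficient vanishes unless $y$ is one of the at most $N$ points of $B(x,r)$. Using $|\xi(x)|\,|\xi(y)|\leqslant\frac12(\mu(x)+\mu(y))$ and symmetry, we get
$$\mathcal E(f)\leqslant\sum_{x,y\in\Supp\mu}\mu(x)\,|T_{xy}|\,\Vert f(x)-f(y)\Vert^2\leqslant N\sum_{x\in\Supp\mu}\mu(x)\max_{\substack{y\in\Supp\mu\\ d(x,y)\leqslant r}}\Vert f(x)-f(y)\Vert^2 .$$
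The two inequalities together prove the theorem.
\end{proof}

\begin{corollary}\label{criterion}
Let $X$ be a metric space of bounded geometry, and let $\psi$ be as in Theorem B. Assume that $\Obs(\mu)\geqslant\psi(H(\mu))$ for every $\mu\in\PR(X)$ of large enough entropy. Then $X$ has property (A).
\end{corollary}

\begin{proof}
Suppose not, and let $r$ be given by Theorem B. We apply that theorem to the function $\psi/(2r^2)$ and to $1$-Lipschitz maps $f$. This yields measures of arbitrarily large entropy with $\Obs(\mu)\leqslant\psi(H(\mu))/2$, contrary to the assumption.
\end{proof}

\subsection{Spaces of finite average distortion}

\begin{theorem}\label{average}
A metric space of subgaussian growth and finite average distortion has property (A).
\end{theorem}

\begin{proof}
By Lemma \ref{growth}, there are $a>1$ and $c>0$ such that $\Obs(\mu)\geqslant c\,H(\mu)(\log H(\mu))^a$ when $H(\mu)$ is large. Let $\psi(u)=\frac c2(u+2)(\log(u+2))^a$. Then $1/\psi$ is integrable, since $a>1$, and Corollary \ref{criterion} applies.
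\end{proof}

The next example shows that, in Theorems B and \ref{average}, only the logarithmic factors could be improved.

\begin{example}\label{sharp}
Building on \cite{AGS}, Ostrovskii \cite{Os} constructed finite connected $3$-regular graphs $G_n$, with girth tending to infinity, which embed in $\ell^1$ with uniformly bounded distortion. The square root of the metric of $\ell^1$ embeds isometrically in a Hilbert space. So we can place copies of the $G_n$ in a Hilbert space in such a way that squared distances in each copy are uniformly comparable to graph distances. After translating them, we may assume that the copies of $G_m$ and $G_n$ are at distance at least $m+n$ for $m\neq n$.

Their union $X$ has finite average distortion, and $\log V(R)=O(R^2)$. It is coarsely equivalent to the coarse disjoint union of the $G_n$, which does not have property (A) by Willett's theorem on graphs of large girth \cite{Wi}. Moreover, Lemma \ref{growth} with $a=0$ gives $\Obs(\mu)\geqslant c\,H(\mu)$ when $H(\mu)$ is large. Hence the conclusion of Theorem B fails on $X$ for every function $\psi(u)=o(u)$.
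\end{example}

\section{Amenability for Hadamard spaces}\label{final}

We now prove a form of Theorem A which also covers the singular spaces of Example \ref{IN}.

\begin{theorem}\label{main}
Let $Y$ be a Hilbert--Hadamard space, or a complete CAT(0) space with $\delta(Y)<1$.
\begin{enumerate}
\item[(i)] Every subset of $Y$ of subgaussian growth has property (A).
\item[(ii)] Every group acting on $Y$ by isometries and satisfying the growth assumption of Theorem A is amenable at infinity.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{barycentre} or Example \ref{IN}, every subset of $Y$ has finite average distortion. So (i) follows from Theorem \ref{average}.

Let $\Gamma$ be as in (ii), and let $X=\Gamma o$. The sets $\{\gamma\mid d(o,\gamma o)\leqslant R\}$ are finite. Hence $\Gamma$ is countable, and the orbit map $\Gamma\to X$ is a coarse equivalence for any proper left-invariant metric on $\Gamma$. All balls of $X$ with a given radius have the same cardinality, so $X$ has subgaussian growth. By (i), $X$ has property (A), and therefore so does $\Gamma$.
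\end{proof}

In finite dimension, the assumption can be read on the volume of the balls around a single point.

\begin{corollary}
Let $Y$ be a finite-dimensional Hadamard manifold such that $\log\vol B(o,R)=O(R^2/(\log R)^a)$ for some $o\in Y$ and $a>1$. Then every discrete group of isometries of $Y$ is amenable at infinity.
\end{corollary}

\begin{proof}
Such a group $\Gamma$ acts properly. So the stabiliser $\Gamma_o$ is finite, and there is $\rho>0$ such that the balls of radius $\rho$ around the points of $\Gamma o$ are disjoint. The number of $\gamma$ with $d(o,\gamma o)\leqslant R$ is then at most $|\Gamma_o|\vol B(o,R+\rho)/\vol B(o,\rho)$, and Theorem \ref{main} applies.
\end{proof}

We end with the two corollaries announced in the introduction.

\begin{corollary}
Let $\Gamma$ be a group of volume preserving diffeomorphisms of a closed Riemannian manifold $M$, and let $\lambda(\gamma)=\big(\int_M(\log\Vert D\gamma\Vert)^2\,d\vol\big)^{1/2}$. Assume that
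$$\log\big|\{\gamma\in\Gamma\mid\lambda(\gamma)\leqslant R\}\big|=O\big(R^2/(\log R)^a\big)$$
for some $a>1$. Then $\Gamma$ is amenable at infinity, and its Baum--Connes assembly map with arbitrary coefficients is split injective.
\end{corollary}

\begin{proof}
Let $Y$ be the space of Example \ref{metrics}, and let $o\in Y$ be the given metric. At a point $p\in M$, the distance between $o$ and its pullback by $\gamma$ is a fixed multiple of $\big(\sum_i(\log\sigma_i)^2\big)^{1/2}$, where the $\sigma_i$ are the singular values of $D_p\gamma$. One of them is $\Vert D_p\gamma\Vert$. Integrating over $M$, we get $d(o,\gamma o)=d(o,\gamma^{-1}o)\geqslant c\,\lambda(\gamma)$ for a constant $c>0$. So Theorem \ref{main} applies. The last assertion holds for every countable group which is amenable at infinity \cite{Hig}.
\end{proof}

\begin{corollary}
Let $Y$ be as in Theorem \ref{main}, and let $Z$ be the vertex set of a connected graph of bounded degree. Assume that there are a Lipschitz map $\varphi:Z\to Y$ and constants $\alpha>1/2$ and $c,C>0$ such that
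$$d(\varphi(x),\varphi(y))\geqslant c\,d(x,y)^\alpha-C$$
for all $x,y\in Z$. Then $Z$ has property (A). In particular, it embeds coarsely in a Hilbert space.
\end{corollary}

\begin{proof}
The preimage of a ball of radius $R$ in $\varphi(Z)$ lies in a ball of radius $O(R^{1/\alpha})$ in $Z$. So it has at most $\exp(O(R^{1/\alpha}))$ points. As $1/\alpha<2$, the set $\varphi(Z)$ has subgaussian growth, and it has property (A) by Theorem \ref{main}. Since $\varphi$ is a coarse equivalence onto its image, $Z$ has property (A) as well. The coarse embedding is then given by \cite{Yu}.
\end{proof}

\begin{thebibliography}{AGuS}

\bibitem[AGS]{AGS} G. Arzhantseva, E. Guentner and J. \v Spakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012).

\bibitem[AGuS]{AGuS} G. Arzhantseva, V. Guba and M. Sapir, \emph{Metrics on diagram groups and uniform embeddings in a Hilbert space}, Comment. Math. Helv. 81 (2006).

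\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BO]{BO} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[El]{El} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013).

\bibitem[GK]{GK} E. Guentner and J. Kaminker, \emph{Exactness and uniform embeddability of discrete groups}, J. London Math. Soc. 70 (2004).

\bibitem[Gr]{Gr} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

\bibitem[GWY]{GWY} S. Gong, J. Wu and G. Yu, \emph{The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert--Hadamard spaces}, Geom. Funct. Anal. 31 (2021); arXiv:1811.02086.

\bibitem[Hig]{Hig} N. Higson, \emph{Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. 10 (2000).

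\bibitem[HR]{HR} N. Higson and J. Roe, \emph{Amenable group actions and the Novikov conjecture}, J. Reine Angew. Math. 519 (2000).

\bibitem[IN]{IN} H. Izeki and S. Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005).

\bibitem[Kas]{Kas} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988).

\bibitem[KS]{KS} J. Koml\'os and E. Szemer\'edi, \emph{Topological cliques in graphs}, Combin. Probab. Comput. 3 (1994).

\bibitem[L\'e]{Le} J. L\'ecureux, \emph{Amenability of actions on the boundary of a building}, Int. Math. Res. Not. (2010).

\bibitem[LI]{LI} \emph{Linear isoperimetric inequalities in cocompact Hadamard spaces}, preprint (2026), arXiv:2612.22848.

\bibitem[Na]{Na} A. Naor, \emph{An average John theorem}, Geom. Topol. 25 (2021); arXiv:1905.01280.

\bibitem[Os]{Os} M. Ostrovskii, \emph{Low-distortion embeddings of graphs with large girth}, J. Funct. Anal. 262 (2012).

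\bibitem[Ro]{Ro} O. Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators}, J. Funct. Anal. 42 (1981).

\bibitem[RW]{RW} J. Roe and R. Willett, \emph{Ghostbusting and property A}, J. Funct. Anal. 266 (2014); arXiv:1303.6532.

\bibitem[Sa]{Sa} H. Sako, \emph{Property A and the operator norm localization property for discrete metric spaces}, J. Reine Angew. Math. 690 (2014); arXiv:1203.5496.

\bibitem[Si]{Si} B. Simon, \emph{Semiclassical analysis of low lying eigenvalues, I}, Ann. Inst. H. Poincar\'e Sect. A 38 (1983).

\bibitem[Te]{Te} R. Tessera, \emph{Quantitative property A, Poincar\'e inequalities, $L^p$-compression and $L^p$-distortion for metric measure spaces}, Geom. Dedicata 136 (2008).

\bibitem[Wi]{Wi} R. Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. 3 (2011).

\bibitem[Yu]{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000).

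\end{thebibliography}

\end{document}
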